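\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title[Frustration-free ground states and PEPS]{Gapped frustration-free ground states\\ need not be PEPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a translation-invariant, finite-range, frustration-free spin system on the square lattice whose ground state is not a projected entangled pair state (PEPS) of bounded bond dimension. The system has a unique ground state and a uniform spectral gap on every torus of side $L\geq5$, and a unique translation-invariant ground state in infinite volume. An exact PEPS representation requires bond dimension $\exp(L^{1-\varepsilon})$.

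We also show that, for PEPS of polylogarithmic bond dimension, the overlap with the ground state tends to zero.
\end{abstract}

\maketitle

\section{Introduction}

Tensor networks are the standard language for ground states of gapped quantum spin systems, and their link to Hamiltonians goes back to Fannes, Nachtergaele and Werner \cite{FNW}. These authors showed that a matrix product state is annihilated by a local interaction, its {\it parent Hamiltonian}, and that generically it is the unique gapped ground state. Verstraete and Cirac introduced the two-dimensional analogue of these states \cite{VC}, and the parent Hamiltonian was extended to this setting in \cite{PVWC}.

\begin{definition}\label{def:PEPS}
Let $\Lambda_L=(\Z/L\Z)^2$. A vector in $(\C^q)^{\otimes\Lambda_L}$ is a {\it projected entangled pair state (PEPS) of bond dimension $D$} if it is obtained by placing a tensor from $\C^q\otimes(\C^D)^{\otimes4}$ at each site, and contracting one pair of $D$-dimensional indices along each edge. We allow the tensors to depend on the site and on $L$.
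\end{definition}

A parent Hamiltonian is {\it frustration-free}: it is a sum of local projections, each of which annihilates the ground state. This article concerns the converse of the parent construction.

\begin{question}\label{q:main}
Let a translation-invariant, finite-range, frustration-free Hamiltonian have a unique ground state and a uniform spectral gap on all large tori. Is the ground state a PEPS of bounded bond dimension?
\end{question}

This is an exact form of the correspondence between PEPS and gapped ground states that Cirac, Garre-Rubio and P\'erez-Garc\'ia discuss in \cite[\S2]{CGP}, and to our knowledge it has remained open. For spin chains, converses were proved by Matsui \cite{Matsui} and Ogata \cite{Ogata}, under hypotheses that include a bound on the degeneracy of open chains. The area-weighted Motzkin chain is gapped for weights below one \cite{ALM} and has unbounded Schmidt rank. However, its ground state is unique only because of boundary terms, and it has several translation-invariant ground states.

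In two dimensions, the known positive results concern entropy and approximation. Anshu, Arad and Gosset proved an area law for locally gapped frustration-free systems \cite{AAG}. Two recent preprints obtain an area law \cite{OAI1}, and PEPS approximations of polynomial bond dimension on the open square grid \cite{OAI2}, from a unique gapped ground state alone. On the negative side, Ge and Eisert found area law states with no efficient description \cite{GE}, but their states are not ground states of local Hamiltonians.

We answer Question \ref{q:main} in the negative. Here $h_p$ denotes the translate of an operator $h$ to the site $p$, and the infinite-volume terminology is recalled in \S2.2.

\begin{theorem}\label{thm:main}
(Theorems \ref{thm:torus}, \ref{thm:gap}, \ref{thm:infinite}, \ref{thm:rank})
For each $0<\varepsilon<1/4$, there are an integer $q$ and a projection $h$ on thirteen $q$-dimensional spins with the following properties.

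\noindent (i) For all $L\geq5$, the kernel of $H_L=\sum_{p\in\Lambda_L}h_p$ is spanned by one unit vector $\Omega_L$. Neither $H_L$ nor any partial sum $\sum_{p\in X}h_p$ has an eigenvalue in $(0,1/2)$.

\noindent (ii) On $\Z^2$ there is exactly one translation-invariant ground state $\omega$. It is the limit of the $\Omega_L$, and its gap is at least $1/2$.

\noindent (iii) These states are not PEPS of bounded bond dimension.
\begin{enumerate}
\item[(a)] For large $L$, any PEPS equal to $\Omega_L$ has $D\geq\exp(L^{1-\varepsilon})$.
\item[(b)] For infinitely many $\ell$, the density matrix of $\omega$ on an $\ell\times\ell$ square has rank at least $\exp(\ell^{2-\varepsilon})$.
\end{enumerate}
\end{theorem}

The rank in (iii)(b) is at most $q^{\ell^2}$ for any state. Thus the area law for the Schmidt rank, called the {\it strong area law} in \cite{GE}, fails almost as badly as it can. By (ii), the failure does not come from a second homogeneous phase. It does not come from topological order either, since a gapped frustration-free path joins $\Omega_L$ to a product state (\S6.2).

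A weaker obstruction survives approximation.

\begin{prop}\label{prop:approxintro}
(Proposition \ref{prop:approx})
If $\Phi_L$ are normalized PEPS of bond dimension at most $\exp((\log L)^{1/4-\varepsilon})$, then $\langle\Phi_L,\Omega_L\rangle\to0$ as $L\to\infty$.
\end{prop}

The state $\Omega_L$ describes a dilute gas of lattice paths. Each path carries two strings of bits, and the sign of its amplitude is given by their inner product. A path that nearly fills a square therefore contributes a large Schmidt rank. The difficulty is that local rules which allow such paths tend to allow closed or dense infinite paths as well, and these produce further ground states. In \S3, we give local rules that force every bi-infinite path onto a fractal of dimension slightly below two. The Hamiltonian is built in \S4, and its bond dimension is bounded in \S5. Further results, and a question that we leave open, are discussed in \S6.

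\section{Background material}

We collect what we need about (1) Schmidt rank and pairs of projections, (2) infinite spin systems, and (3) Wang tiles.

\subsection{Schmidt rank and pairs of projections}

Fix a set $\Sigma$ with $q$ elements. A {\it configuration} is a map $c$ from the set of sites to $\Sigma$. On a torus, the vectors $\ket{c}$ form an orthonormal basis, and we write $\phi(c)$ for the coefficients of a vector $\phi$. A set $A$ of sites turns $\phi$ into a matrix, with rows indexed by configurations on $A$ and columns by configurations on its complement. The rank and singular values of this matrix are the {\it Schmidt rank} and {\it Schmidt coefficients} of $\phi$ across $A$.

\begin{lemma}\label{lem:PEPS}
A PEPS of bond dimension $D$ has Schmidt rank at most $D^{4\ell}$ across an $\ell\times\ell$ square. The same holds for its image under a tensor product of one-site operators.
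\end{lemma}

\begin{proof}
The matrix factors through the indices on the edges that leave the square, and there are at most $4\ell$ of these. One-site operators can be absorbed into the tensors.
\end{proof}

As in \cite{Knabe,FNW}, we will bound the gap by squaring the Hamiltonian. The next lemma controls the cross terms.

\begin{lemma}\label{lem:angle}
Let $Q,Q',h,h'$ be orthogonal projections on a finite-dimensional space. Suppose that $Q$ and $Q'$ commute, that $\|h-Q\|\leq\eta$ and $\|h'-Q'\|\leq\eta$, and that $\dim\ker(h+h')\geq\dim\ker(Q+Q')$. Then
\[
hh'+h'h\geq-2\eta(h+h').
\]
\end{lemma}

\begin{proof}
Put $r=\dim\ker(Q+Q')$. The nonzero eigenvalues of $Q+Q'$ are at least $1$. By Weyl's inequality, all but the lowest $r$ eigenvalues of $h+h'$ are at least $1-2\eta$. The lowest $r$ vanish by hypothesis. Hence $(h+h')^2\geq(1-2\eta)(h+h')$, which is the assertion.
\end{proof}

\subsection{Infinite spin systems}

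Let $h_p$ ($p\in\Z^2$) be the translates of a local projection, and put $[H,O]=\sum_p[h_p,O]$ for a local operator $O$. A state $\omega$ of the quasi-local algebra is a {\it ground state} if $\omega(O^*[H,O])\geq0$ for all local $O$. It has {\it gap at least $g$} if
\begin{equation}\label{eq:gapdef}
\omega(O^*[H,O])\geq g\left(\omega(O^*O)-|\omega(O)|^2\right)
\end{equation}
for all local $O$. We use one standard theorem \cite[\S6.2.7]{BR}: a translation-invariant state is a ground state if and only if it minimizes the energy per site $\omega(h_0)$ among translation-invariant states.

\subsection{Tiles and snakes}

We identify the four {\it sides} of a site with the four unit vectors of $\Z^2$, and {\it neighbor} always means nearest neighbor.

\begin{definition}\label{def:tiles}
A {\it tile} has a color on each side. Tiles at $p$ and $p+s$ {\it match} if side $s$ of the first and side $-s$ of the second have the same color. A {\it partial tiling} places tiles on some set of sites so that all neighboring tiles match.

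A finite tile set is {\it directed} if each tile has an {\it entry} side and a different {\it exit} side, such that an edge along which two tiles match is the exit of one exactly when it is the entry of the other. A {\it snake} in a partial tiling is a sequence of tiled sites $p_i$ in which $p_{i+1}-p_i$ is the exit side of the tile at $p_i$.
\end{definition}

A site has at most one successor and at most one predecessor. We regard a closed snake as a periodic bi-infinite one.

\section{Tiles whose infinite snakes are sparse}

Kari constructed directed tiles whose infinite snakes must fill arbitrarily large squares \cite{Kari}; see also \cite{AKKRS}. We need snakes that come close to doing so, and yet have density zero. The decorations below are adapted from the self-simulating tiles of Fernique and Ollinger \cite{FO}. Our substitution leaves holes, and only the sites of a snake are assumed to be tiled, so we give the full proof.

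\medskip
\noindent{\it Notation.} Fix an even integer $m\geq4$, and put
\[
N=2m+1,\qquad M=N^2-2,\qquad K=\{-m,\dots,m\}^2.
\]
A {\it type} is an ordered pair $\theta=(s_0,s_1)$ of distinct sides.

\begin{lemma}\label{lem:path}
For each type $\theta=(s_0,s_1)$, there is a self-avoiding lattice path $\pi_\theta$ in $K$ from $ms_0$ to $ms_1$ that misses exactly two sites. The missed sites are neighbors, and they lie neither on the coordinate axes nor on the perimeter of $K$.
\end{lemma}

\begin{proof}
Begin with the path that runs along the axes from $ms_0$ to $0$ to $ms_1$. Suppose that $u,v$ are consecutive on a path, that $s$ is a side perpendicular to $v-u$, and that $u+s,v+s$ are unvisited. Then we may {\it push} the path, replacing $u,v$ by $u,u+s,v+s,v$.

For $1\leq j\leq m/2$, consider the frame $\{u:2j-1\leq\|u\|_\infty\leq2j\}$. The initial path crosses it in two pairs of consecutive sites, and these pairs cut the frame into two corridors of width two. Starting from each pair, sweep out the corridor that follows it clockwise by repeated pushes. At a corner, push until the $2\times2$ corner square is filled. The two sites of this square that face the next stretch are then consecutive on the path, so the sweep can continue.

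This procedure visits all of $K$. To obtain $\pi_\theta$, omit the last push in one corridor of the frame $j=1$. That push fills half of a corner square, so the two omitted sites are as required.
\end{proof}

Let $K_\theta$ be the set of $M$ sites on $\pi_\theta$. Extend $\pi_\theta$ by a first step from $(m+1)s_0$ and a last step to $(m+1)s_1$. A {\it symbol} is a pair $d=(\theta,u)$ with $u\in K_\theta$, and it is {\it central} if $u=0$. Let $\mc{D}$ be the set of symbols. The entry and exit sides of $d$ are the sides through which the extended path enters and leaves $u$. They form a type, which we denote by $\operatorname{type}(d)$.

A side $s$ of $d=(\theta,u)$ is {\it inner} if $u+s\in K$, and {\it outer} otherwise. It is {\it axial} if $u\in\Z s$, and {\it plain} otherwise. A noncentral symbol has at least two plain inner sides, and its axial sides, if any, are an opposite pair. The {\it arrow} on a side is the direction in which the extended path crosses it, or $0$ if it is not crossed. Define the {\it label}
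\[
\lambda_s(d)=
\begin{cases}
(\theta,\{u,u+s\}) & \text{if $s$ is inner},\\
\text{the arrow on $s$} & \text{if $s$ is outer}.
\end{cases}
\]
In both cases the label determines the arrow. Let $\mc{L}$ be the set of labels.

\begin{definition}\label{def:T}
A tile of $\mc{T}$ consists of a symbol $d=(\theta,u)$ and four {\it messages} $y_s\in\mc{L}\sqcup(\mc{D}\times\mc{L})$. Its side $s$ has color $(\lambda_s(d),y_s)$, and its entry and exit are those of $d$. If $d$ is noncentral, we require a {\it parent} symbol $\hat d$, with $\operatorname{type}(\hat d)=\theta$, such that:
\begin{enumerate}
\item[(T1)] $y_s=(\hat d,\lambda_s(d))$ for each plain inner side $s$;
\item[(T2)] $y_s=\lambda_s(\hat d)$ for each plain outer side $s$;
\item[(T3)] if $u=js$ with $j>0$, then $y_s=y_{-s}$, and moreover $y_s\in\mc{D}\times\{\lambda_s(\hat d)\}$ in case $s$ is a plain inner side of $\hat d$.
\end{enumerate}
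If $d$ is central, we require instead that:
\begin{enumerate}
\item[(T4)] the four messages are those of some noncentral tile.
\end{enumerate}
\end{definition}

The set $\mc{T}$ is finite and nonempty. It is directed because matching sides carry the same arrow.

\begin{theorem}\label{thm:snakes}
Let $n\geq0$.
\begin{enumerate}
\item[(a)] There is a partial tiling by $\mc{T}$ which consists of one snake of $2M^n+1$ distinct sites and lies in a square of side $3N^n$. A subsquare $A$ of side $N^n$ contains the first $M^n$ sites of the snake and none of the others.
\item[(b)] In any partial tiling of $\Z^2$ by $\mc{T}$, the bi-infinite snakes together cover at most $(M/N^2)^n(r+2N^n)^2$ sites of any $r\times r$ square.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\tau=(\hat d,(y_s))$ be a tile, and let $\theta=\operatorname{type}(\hat d)$. We define a tiling $B(\tau)$ of $K_\theta$, the {\it block} of $\tau$. The site $u$ receives the symbol $(\theta,u)$, and every noncentral site receives the parent $\hat d$. The center receives the messages $(y_s)$, and the sites $js$ with $j>0$ carry $y_s$ on both axial sides. Condition (T3) holds by (T1) for $\tau$. Condition (T4) holds because the messages of any tile are those of a noncentral tile. Neighboring tiles match by construction. We first establish three claims.

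\begin{claim}\label{cl:block}
A tiling of $K_\theta$ that has the symbol $(\theta,u)$ at each site $u$ is the block of a unique tile.
\end{claim}

\begin{claim}\label{cl:match}
Blocks $B(\tau)$ and $B(\tau')$ centered at $0$ and $Ns$ match if and only if the tiles $\tau$ and $\tau'$ placed at $0$ and $s$ match.
\end{claim}

\noindent By Claim \ref{cl:match}, we may replace the tile at each site $p$ of a partial tiling by its block centered at $Np$. We denote this substitution by $B$ as well. It takes partial tilings to partial tilings, and snakes to snakes.

\begin{claim}\label{cl:desub}
Every bi-infinite snake, together with its tiles, is a translate of the image under $B$ of a bi-infinite snake.
\end{claim}

\noindent{\it Proof of Claim \ref{cl:block}:}
Each ring $\|u\|_\infty=j$, with $1\leq j\leq m$, is a cycle whose edges cross plain sides. It stays connected when the two missed sites are removed. Consecutive rings are joined across a plain side in any quadrant without missed sites. So by (T1), all noncentral tiles have the same parent $\hat d$. Let $(y_s)$ be the messages of the center. By (T3), the message $y_s$ is carried along all the sites $js$ with $j>0$. It remains to show that $(\hat d,(y_s))$ is a tile.

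By (T4), there is a noncentral tile $(d',(y_s))$. This suffices if $\hat d$ is central. Suppose that $\hat d$ is noncentral. By (T3), we have $y_s\in\mc{D}\times\{\lambda_s(\hat d)\}$ for each plain inner side $s$ of $\hat d$. There are at least two such sides, and they have different labels, hence different messages. So they cannot all be axial for $d'$. Let $s$ be one that is plain for $d'$. Since $y_s\in\mc{D}\times\mc{L}$, the side $s$ is inner for $d'$, and (T1) gives $\lambda_s(d')=\lambda_s(\hat d)$. An inner label and its side determine the symbol. Thus $d'=\hat d$, as needed.

\medskip
\noindent{\it Proof of Claim \ref{cl:match}:}
Write $\tau=(\hat d,(y_s))$ and $\tau'=(\hat d',(y'_s))$. The two facing rows or columns are completely tiled. Away from their midpoints, the facing colors are $(0,\lambda_s(\hat d))$ and $(0,\lambda_{-s}(\hat d'))$. At the midpoints, the messages are $y_s$ and $y'_{-s}$, and the labels are the arrows determined by $\lambda_s(\hat d)$ and $\lambda_{-s}(\hat d')$. So the blocks match exactly when $(\lambda_s(\hat d),y_s)=(\lambda_{-s}(\hat d'),y'_{-s})$.

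\medskip
\noindent{\it Proof of Claim \ref{cl:desub}:}
Let a site $p$ of the snake have the symbol $(\theta,u)$. The inner labels force the snake to follow $(p-u)+\pi_\theta$ in both directions, with the corresponding symbols. By Claim \ref{cl:block}, this stretch of the snake is a block centered at $p-u$.

The snake leaves this block through an outer side $s_1$. The entry side of the next tile is then outer too, so that tile is the first of its own block. Hence the centers of the two blocks differ by $Ns_1$. All centers therefore lie in one coset of $N\Z^2$. Two stretches with the same center are the same block, since $\theta$ can be read at the center. By Claim \ref{cl:match}, the tiles corresponding to these blocks form a partial tiling, and in it they form a bi-infinite snake.

\medskip
We return to the theorem. By induction, $B^n(\tau)$ is a snake of $M^n$ distinct sites that lies in a square of side $N^n$ and covers the whole perimeter of that square. For (a), apply $B^n$ to the first three sites of any block, and keep the first $2M^n+1$ sites of the result.

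For (b), apply Claim \ref{cl:desub} $n$ times. It shows that each bi-infinite snake is a union of translates of patterns $B^n(\tau)$, lying in disjoint squares of side $N^n$. Two bi-infinite snakes have either the same sites or no common site. In the second case their squares are disjoint too, because two intersecting squares of equal size have intersecting perimeters. So the bi-infinite snakes are covered by disjoint squares of side $N^n$, each containing exactly $M^n$ of their sites. At most $(r+2N^n)^2/N^{2n}$ of these squares meet a given $r\times r$ square.
\end{proof}

\section{A frustration-free Hamiltonian with a unique gapped ground state}

In this section, we define the interaction and prove parts (i) and (ii) of Theorem \ref{thm:main}. Its terms prescribe the ratio of the amplitudes of two configurations that differ by a local move, in the manner of Rokhsar and Kivelson \cite{RK}. The nested correlations between bits and the small weight $t$ are modeled on the colored and area-weighted Motzkin chains \cite{MS,ZAK}. Hierarchical tilings were earlier built into Hamiltonians in \cite{CPW}.

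\medskip
\noindent{\it Notation.} There are seven {\it letters}: the {\it marker} $\#$, the {\it bits} $0^-,1^-,0^+,1^+$, and the {\it holes} $\circ^-,\circ^+$. The superscript is the {\it sign} of the letter. A site is either {\it vacant} or carries a tile of $\mc{T}$ together with a letter. Let $\Sigma$ be the set of these $q=7|\mc{T}|+1$ possibilities. Fix
\[
0<t\leq\frac{1}{200\sqrt q}.
\]
We work on $\Z^2$ or on $\Lambda_L$ with $L\geq5$.

\begin{definition}\label{def:moves}
A site with a minus letter {\it points at} the neighbor across its exit side. A site with a plus letter points at the neighbor across its entry side. The sites pointing at $p$ are the {\it feeders} of $p$.

A nonvacant site is {\it defective} if its tile fails to match a neighboring tile, or if it points at a site that carries neither $\#$ nor a letter of its own sign. A configuration is {\it legal} if it has no defective site.

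A site $p$ is {\it active} if it carries a hole or $\#$, all its feeders carry bits, and neither $p$ nor any of its neighbors is defective. In this case a hole has at most one feeder, which has the same sign, and a marker has at most one feeder of each sign. The {\it move} $c\mapsto\mu_pc$ at an active site $p$ is defined as follows.
\begin{enumerate}
\item[(M1)] If $p$ has no feeder, then $p$ becomes vacant.
\item[(M2)] If $p$ carries a hole and has a feeder, then the two exchange letters.
\item[(M3)] If $p$ carries $\#$ and has feeders, then the bit on each feeder becomes a hole of the same sign.
\end{enumerate}
Put $\sigma_p(c)=-1$ if the move is of type (M3) and removes both a $1^-$ and a $1^+$. Put $\sigma_p(c)=1$ otherwise.
\end{definition}

\begin{lemma}\label{lem:moves}
Let $p\neq p'$ be sites.
\begin{enumerate}
\item[(a)] A move does not change the set of defective sites.
\item[(b)] If $p$ and $p'$ are active in $c$, then $p'$ is active in $\mu_pc$. Moreover, $\sigma_{p'}(\mu_pc)=\sigma_{p'}(c)$ and $\mu_{p'}\mu_pc=\mu_p\mu_{p'}c$.
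\item[(c)] There is no infinite sequence of moves at the sites $p$ and $p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Moves (M2) and (M3) preserve all tiles, signs and markers. Move (M1) removes a tile that matches its neighbors and at which nothing points.

(b) A move changes only the active site and its feeders. Active sites do not carry bits, and a bit points at only one site. So $p$ and its feeders are disjoint from $p'$ and its feeders. No move creates a pointer. Hence the move at $p$ preserves the letter of $p'$, its set of feeders, and their letters. Now apply (a).

(c) Give vacant sites weight $0$, holes and markers weight $1$, and bits weight $2$. The total weight of $p$, $p'$ and their neighbors drops under (M1) and (M3), and is preserved by (M2). So an infinite sequence eventually consists of moves (M2). Such a move at $p$ leaves a bit at $p$, and $p$ can regain a hole only by feeding $p'$. Thus $p$ and $p'$ would have the same sign, have matching tiles, and point at each other. Their common edge would then be both the entry and the exit of one tile, which is impossible.
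\end{proof}

\begin{definition}\label{def:h}
Let $Q_p$ be the projection onto the span of the configurations in which $p$ is defective or active. Put $T_p\ket{c}=\sigma_p(c)\ket{\mu_pc}$ if $p$ is active in $c$, and $T_p\ket{c}=0$ otherwise. The interaction $h_p$ is the orthogonal projection onto the range of $Q_p-tT_p$.
\end{definition}

These operators act on the thirteen sites within graph distance two of $p$, and they are translates of those at the origin. A vector $\phi$ satisfies $h_p\phi=0$ if and only if
\begin{equation}\label{eq:kernel}
\phi(c)=
\begin{cases}
0&\text{whenever $p$ is defective in $c$},\\
t\,\sigma_p(c)\,\phi(\mu_pc)&\text{whenever $p$ is active in $c$}.
\end{cases}
\end{equation}
We now solve these equations.

\begin{definition}\label{def:word}
A {\it word} $\gamma$ is a legal configuration whose nonvacant sites form a finite snake that carries, in order, some minus letters, one marker, and some plus letters. Either side of the marker may be empty. Write $|\gamma|$ for the number of sites. Two words are {\it compatible} if they are disjoint and their tiles match wherever they are neighbors.

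Let $a_1,\dots,a_i$ and $b_1,\dots,b_j$ be the values of the minus bits and the plus bits of $\gamma$, each listed outward from the marker. Define
\[
\nu(\gamma)=|\gamma|+\max(i,j)+\sum_{\text{bits}}(\operatorname{dist}-1),
\qquad
\psi(\gamma)=(-1)^{\sum_{r\leq\min(i,j)}a_rb_r}\;t^{\nu(\gamma)}.
\]
Here $\operatorname{dist}$ is the distance from the bit to the marker along the snake.
\end{definition}

\begin{example}
Suppressing the tiles, we have moves
\[
1^-\ {\circ^-}\ \#\ 1^+\ \longmapsto\ {\circ^-}\ 1^-\ \#\ 1^+\ \longmapsto\ {\circ^-}\ {\circ^-}\ \#\ {\circ^+},
\]
after which four moves (M1) erase the word. The second move has $\sigma=-1$, and the initial word has $\psi=-t^6$.
\end{example}

\begin{lemma}\label{lem:word}
Every word $\gamma$ has an active site. If $p$ is active in $\gamma$, then $\mu_p\gamma$ is a word or is empty, and $\psi(\gamma)=t\,\sigma_p(\gamma)\,\psi(\mu_p\gamma)$, where $\psi(\emptyset)=1$.
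\end{lemma}

\begin{proof}
If one side of the marker contains holes, then the outermost of these is active. If there are no holes, then the marker is active.

Move (M1) deletes a terminal hole or a lone marker, and lowers $|\gamma|$ by one. Move (M2) brings one bit a step closer to the marker. Neither changes the lists of bit values. Move (M3) with two feeders deletes $a_1$ and $b_1$, and has $\sigma_p=(-1)^{a_1b_1}$. If (M3) has one feeder, then the other side of the word is empty. In both cases (M3) lowers $\max(i,j)$ by one. So each move lowers $\nu$ by one, and changes the sign of $\psi$ by $\sigma_p$.
\end{proof}

\begin{theorem}\label{thm:torus}
The legal configurations on $\Lambda_L$ are exactly the unions of pairwise compatible words. The kernel of $H_L$ is spanned by
\begin{equation}\label{eq:Omega}
\Omega_L=Z_L^{-1/2}\sum_{c\text{ legal}}\ \Big(\prod_{\gamma\text{ a word of }c}\psi(\gamma)\Big)\ket{c},
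\end{equation}
where $Z_L$ is the normalizing constant.
\end{theorem}

\begin{proof}
A union of compatible words is legal. Conversely, follow the pointers from a signed letter in a legal configuration. They lead along a snake, in a constant direction, until they reach a marker. If they never reach one, then the torus contains a closed snake. This lifts to a bi-infinite snake in a periodic partial tiling of $\Z^2$, so such snakes have density at least $L^{-2}$. That contradicts Theorem \ref{thm:snakes}(b), on letting $r\to\infty$ and then $n\to\infty$. Hence every signed letter leads to a marker. Each marker forms a word with the sites leading to it, and this decomposition is unique.

By Lemmas \ref{lem:moves}(a) and \ref{lem:word}, the vector \eqref{eq:Omega} satisfies \eqref{eq:kernel} at every site. Any solution of these equations vanishes on illegal configurations. By Lemma \ref{lem:word}, every legal configuration is reduced to the vacant one by finitely many moves. So a solution is determined by its value on the vacant configuration.
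\end{proof}

\begin{theorem}\label{thm:gap}
For any finite set $X$ of sites, $H_X=\sum_{p\in X}h_p$ has no eigenvalue in $(0,1/2)$.
\end{theorem}

\begin{proof}
We may work on a torus. A configuration has at most $q$ preimages under $\mu_p$: at most $q$ if $p$ is vacant, one if $p$ carries a bit, four if $p$ carries $\#$, and none otherwise. Thus $T_pT_p^*$ is diagonal with entries at most $q$, and $\|tT_p\|\leq1/200$. Since $Q_p-tT_p=(1-tT_p)Q_p$, the projections $h_p$ and $Q_p$ have the same rank. Therefore
\[
\|h_p-Q_p\|=\|(1-h_p)Q_p\|=\|(1-h_p)\,tT_p\|\leq1/200.
\]

Fix $p\neq p'$. We claim that $\dim\ker(h_p+h_{p'})\geq\dim\ker(Q_p+Q_{p'})$. The argument is that of the diamond lemma \cite{Newman,Bergman}. Call a configuration {\it reduced} if neither $p$ nor $p'$ is defective or active. The reduced configurations form a basis of $\ker(Q_p+Q_{p'})$.

Suppose that neither site is defective in $c$. By Lemma \ref{lem:moves}(a,c), every maximal sequence of moves at $p$ and $p'$ takes $c$ to a reduced configuration $\bar c$. Let $\kappa(c)$ be the product of the factors $t\sigma$ along the sequence. Then $\bar c$ and $\kappa(c)$ depend only on $c$, by induction on the length of the longest such sequence. Indeed, if two sequences begin with different moves, then by induction and Lemma \ref{lem:moves}(b) we may reroute both through $\mu_p\mu_{p'}c$, with the same factor.

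Now let $f$ be any function on the reduced configurations. Put $\phi(c)=0$ if $p$ or $p'$ is defective in $c$, and $\phi(c)=\kappa(c)f(\bar c)$ otherwise. Then $\phi$ extends $f$ and satisfies \eqref{eq:kernel} at both $p$ and $p'$. This proves the claim.

Lemma \ref{lem:angle} now gives $h_ph_{p'}+h_{p'}h_p\geq-(h_p+h_{p'})/100$. The support of $h_p$ meets that of $h_{p'}$ for at most $40$ sites $p'\neq p$, and $h_ph_{p'}\geq0$ for all other $p'$. Hence $H_X^2\geq(1-40/100)H_X$.
\end{proof}

\noindent{\it Notation.} Put $w(\gamma)=\psi(\gamma)^2$, so that $w(\gamma)\leq t^{2|\gamma|}$. A word through a given site $x$ is determined by its sequence of entries from $\Sigma$ and the position of $x$ in that sequence. Hence, on a torus or on $\Z^2$,
\begin{equation}\label{eq:sum}
\sum_{\gamma\ni x}4^{|\gamma|}w(\gamma)\leq\sum_{j\geq1}j\,(4qt^2)^j<10^{-3}.
\end{equation}
A {\it family} $\Gamma$ is a finite set of pairwise compatible words, which we also view as a configuration. Write $|\Gamma|$ for its number of sites, and $\psi(\Gamma)$, $w(\Gamma)$ for the products over its words. A word that is incompatible with a member of $\Gamma$ contains a site of $\Gamma$ or a neighbor of one. There are at most $5|\Gamma|$ such sites.

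\begin{theorem}\label{thm:infinite}
There is exactly one translation-invariant ground state $\omega$ on $\Z^2$. It is the limit of the $\Omega_L$ on local operators, and it has gap at least $1/2$.
\end{theorem}

\begin{proof}
Any limit point of the $\Omega_L$ is translation invariant and vanishes on each $h_p$. It satisfies \eqref{eq:gapdef} with $g=1/2$, because each $\Omega_L$ does. By \S2.2, it suffices to show that a translation-invariant state $\omega$ with $\omega(h_0)=0$ is uniquely determined.

Let $\xi$ be the GNS vector of such a state, so that $h_p\xi=0$ for all $p$. The diagonal operators have a spectral measure, which assigns a projection $\one_E$ to each Borel set $E\subseteq\Sigma^{\Z^2}$. Then $\PP(E)=\|\one_E\xi\|^2$ is a translation-invariant probability measure. We proceed through the following claims.

\begin{claim}\label{cl:finite}
Almost every configuration is a union of pairwise compatible words.
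\end{claim}

\noindent From now on, events are taken inside this set of configurations. For a family $\Gamma$, let $E_\Gamma$ be the event that every member of $\Gamma$ is a word of $c$. Let $F_\Gamma$ be the event that every word of $c$ is compatible with every member of $\Gamma$. Let $U_\Gamma$ be the matrix unit on the sites of $\Gamma$ that takes the vacant pattern to $\Gamma$.

\begin{claim}\label{cl:insert}
We have $\one_{E_\Gamma}\xi=\psi(\Gamma)\,U_\Gamma\one_{F_\Gamma}\xi$.
\end{claim}

\begin{claim}\label{cl:prob}
Let $\mc{W}$ be a set of words with $\sum_{\gamma\in\mc{W}}w(\gamma)<\infty$. The probability that no word of $c$ lies in $\mc{W}$ does not depend on $\omega$.
\end{claim}

\noindent{\it Proof of Claim \ref{cl:finite}:}
By \eqref{eq:kernel}, almost every configuration is legal. It remains to show that every maximal run of letters of equal sign along a snake is finite and not closed. Average Theorem \ref{thm:snakes}(b) over $\PP$, and let $r\to\infty$ and then $n\to\infty$. This shows that almost surely no site lies on a bi-infinite snake.

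For runs that are infinite in one direction only, we use mass transport. Let $f(x,y)$ be the probability that $x$ lies on such a run whose endpoint is $y$. By invariance, $\sum_xf(x,0)=\sum_yf(0,y)\leq1$. If the origin were such an endpoint with positive probability, the first sum would be infinite.

\medskip
\noindent{\it Proof of Claim \ref{cl:insert}:}
Let $G$ consist of the sites of $\Gamma$ and their neighbors. Among configurations with no defective site in $G$, consider two sets defined by local conditions. In $E'$, the pattern $\Gamma$ is present and no other site points into it. In $F'$, the sites of $\Gamma$ are vacant, and the tiles of $\Gamma$ would match all neighboring tiles. These sets agree with $E_\Gamma$ and $F_\Gamma$ up to null sets.

Erasing $\Gamma$ is a bijection $E'\to F'$. By Lemma \ref{lem:word}, it is achieved by moves at sites of $\Gamma$ whose factors $t\sigma$ multiply to $\psi(\Gamma)$. So by \eqref{eq:kernel}, the local operator $\one_{E'}-\psi(\Gamma)U_\Gamma\one_{F'}$ vanishes on the kernel of $H_G$. It is therefore a left multiple of $H_G$, and it annihilates $\xi$.

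\medskip
\noindent{\it Proof of Claim \ref{cl:prob}:}
This is the contraction argument for a dilute gas; compare \cite[Chapter 4]{Ruelle}. Put $\rho(\Gamma)=\PP(E_\Gamma)$. Claim \ref{cl:insert} gives $\rho(\Gamma)=w(\Gamma)\PP(F_\Gamma)\leq w(\Gamma)$. By inclusion-exclusion, the probability in the claim is the absolutely convergent sum
\[
\sum_{\Delta\subseteq\mc{W}}(-1)^{\operatorname{card}\Delta}\rho(\Delta),
\]
taken over families $\Delta$. So it suffices to show that $\rho$ does not depend on $\omega$. Let $\mc{W}_\Gamma$ be the set of words incompatible with some member of $\Gamma$. The same formula gives
\[
\rho(\Gamma)=w(\Gamma)\sum_{\Delta\subseteq\mc{W}_\Gamma}(-1)^{\operatorname{card}\Delta}\rho(\Delta).
\]
Let $\delta$ be the difference of the functions $\rho$ for two states. Then $\delta(\emptyset)=0$, and $C=\sup_\Gamma|\delta(\Gamma)|/(4^{|\Gamma|}w(\Gamma))$ is finite. For $\Gamma\neq\emptyset$, the estimate \eqref{eq:sum} yields
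\[
|\delta(\Gamma)|\leq C\,w(\Gamma)\prod_{\gamma\in\mc{W}_\Gamma}\big(1+4^{|\gamma|}w(\gamma)\big)\leq C\,w(\Gamma)\,e^{|\Gamma|/200}\leq\tfrac12\,C\,4^{|\Gamma|}w(\Gamma).
\]
Hence $C=0$.

\medskip
Finally, we compute $\omega(O)$ for a matrix unit $O=\ket{\beta'}\bra{\beta}$ on a finite set $X$. Let $X^+$ consist of $X$ and its neighbors, and let $V$ be the event that $X^+$ is vacant. Consider families $\Gamma$ all of whose words meet $X^+$. Let $\xi_\Gamma$ be the projection of $\xi$ onto the event that $\Gamma$ is exactly the set of words meeting $X^+$. Then $\xi$ is the orthogonal sum of the $\xi_\Gamma$, and Claim \ref{cl:insert} gives
\[
\xi_\Gamma=\psi(\Gamma)\,U_\Gamma\one_{F_\Gamma\cap V}\,\xi.
\]

Two unions of words that agree outside $X$ have the same words disjoint from $X^+$. So $\langle\xi_{\Gamma'},O\xi_\Gamma\rangle$ vanishes unless $\Gamma$ and $\Gamma'$ agree outside $X$ and restrict to $\beta$ and $\beta'$ on $X$. For such a pair, $U_{\Gamma'}^*OU_\Gamma$ is the identity on the range of $\one_{F_\Gamma\cap V}$. Summing over these pairs, we get
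\[
\omega(O)=\sum_{(\Gamma,\Gamma')}\psi(\Gamma)\,\psi(\Gamma')\;\PP(F_\Gamma\cap F_{\Gamma'}\cap V).
\]
By Claim \ref{cl:prob} and \eqref{eq:sum}, the right-hand side does not depend on $\omega$.
\end{proof}

\section{The bond dimension of the ground state}

We now prove part (iii) of Theorem \ref{thm:main}. Put $\alpha=\log M/\log N$. For $m=4$ we have $\alpha=\log79/\log9>1.98$, and $\alpha\to2$ as $m\to\infty$. Given $\varepsilon$, we choose $m$ so that $\alpha>2-\varepsilon$.

\medskip
\noindent{\it Notation.} For $n\geq0$, put $\ell=N^n$ and $k=M^n=\ell^\alpha$. For $a,b\in\{0,1\}^k$, let the {\it test word} $\gamma_{a,b}$ be the snake of Theorem \ref{thm:snakes}(a) with the letters
\[
a_k^-\ \cdots\ a_1^-\ \#\ b_1^+\ \cdots\ b_k^+.
\]
The minus letters lie in the $\ell\times\ell$ square $A$, and all other letters lie outside it. Since $\nu(\gamma_{a,b})=(2k+1)+k+k(k-1)=(k+1)^2$, we have
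\begin{equation}\label{eq:hadamard}
\psi(\gamma_{a,b})=t^{(k+1)^2}(-1)^{a\cdot b}.
\end{equation}
Up to a nonzero scalar, this is an orthogonal matrix of size $2^k$.

\begin{theorem}\label{thm:rank}
The following statements hold.
\begin{enumerate}
\item[(a)] If $\Omega_L$ is a PEPS of bond dimension $D$, then $\log_2D\geq\frac14\big(\frac{L}{3N}\big)^{\alpha-1}$.
\item[(b)] For $\ell=N^n$, the density matrix of $\omega$ on an $\ell\times\ell$ square has rank at least $2^{\ell^\alpha}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Take the largest $n$ with $3N^n<L$, so that $\ell\geq L/(3N)$. The test words are then words on $\Lambda_L$. By \eqref{eq:Omega}, the matrix of $\Omega_L$ across $A$ has a nonzero multiple of \eqref{eq:hadamard} as a submatrix. Lemma \ref{lem:PEPS} gives $D^{4\ell}\geq2^k$. Thus $\log_2D\geq\ell^{\alpha-1}/4$.

(b) Let $R$ be a square that contains $A$, the test words, and their neighbors. Let $V$ be the event that $R$ is vacant. On a large torus, separate the words of a configuration that meet $R$ from those that do not. By \eqref{eq:sum}, this shows that $V$ has probability at least
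\[
\prod_{\gamma\cap R\neq\emptyset}(1+w(\gamma))^{-1}\geq e^{-|R|/1000}.
\]
Passing to the limit, we get $\one_V\xi\neq0$, where $\xi$ is the GNS vector of $\omega$.

Write $\ket{a}$ and $\ket{b}$ for the restrictions of $\gamma_{a,b}$ to $A$ and to $R\setminus A$. Suppose that $v=\sum_av_a\ket{a}$ lies in the kernel of the density matrix on $A$. Then, for each $b$, the operator $\ket{\text{vacant}}(\bra{v}\otimes\bra{b})$ on $R$ annihilates $\xi$. By Claim \ref{cl:insert}, this says that
\[
\Big(\sum_a\overline{v_a}\,\psi(\gamma_{a,b})\Big)\one_V\xi=0\qquad\text{for all }b.
\]
So $v=0$ by \eqref{eq:hadamard}. The density matrix is thus injective on a subspace of dimension $2^k$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}. Rank is lower semicontinuous, so (b) also shows that $\omega$ is not a limit of PEPS of bounded bond dimension, whatever tensors and boundary conditions are used along the sequence.

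\section{Further results}

\subsection{Approximation by PEPS}

A large test word is unlikely to occur at a given position. On a sufficiently large torus, however, it is likely to occur somewhere, and this yields Proposition \ref{prop:approxintro}.

\begin{prop}\label{prop:approx}
Let $\ell$ and $k$ be as in \S5, and put $J=\lfloor L/(3\ell+1)\rfloor^2$. Every normalized PEPS $\Phi$ of bond dimension $D$ satisfies
\begin{equation}\label{eq:overlap}
|\langle\Phi,\Omega_L\rangle|\leq D^{2\ell}\,2^{-k/2}+\exp\big(-\tfrac12J\,t^{2(k+1)^2}\big).
\end{equation}
Consequently, the overlap tends to $0$ as $L\to\infty$ if $\log D\leq(\log L)^{1/4-\varepsilon}$.
\end{prop}

\begin{proof}
Give the configuration $c$ probability $\Omega_L(c)^2$. Place $J$ translates of the snake of Theorem \ref{thm:snakes}(a) on $\Lambda_L$, so that no two contain equal or neighboring sites. Let $E_j$ be the event that a test word on the $j$th translate is a word of $c$. Let $\mc{W}_j$ be the set of words that contain a site of this translate or a neighbor of one.

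Condition on the words of $c$ outside $\mc{W}_j$. These determine the events $E_i$ for $i\neq j$, and they are compatible with all $4^k$ test words on the $j$th translate. By \eqref{eq:sum}, the conditional probability of $E_j$ is at least
\[
4^k\,t^{2(k+1)^2}\prod_{\gamma\in\mc{W}_j}(1+w(\gamma))^{-1}\geq4^k\,t^{2(k+1)^2}e^{-(2k+1)/200}\geq t^{2(k+1)^2}.
\]
So the probability that no $E_j$ occurs is at most $\exp(-Jt^{2(k+1)^2})$. These configurations account for the second term of \eqref{eq:overlap}.

The {\it shape} of a configuration is what remains when the values of its bits are forgotten. The projection $\Pi$ onto a given shape is a tensor product of one-site projections. Suppose that the shape lies in $E_j$. Then $\Pi\Omega_L$ is the tensor product of $\sum_{a,b}(-1)^{a\cdot b}\ket{\gamma_{a,b}}$, on the sites of the $j$th translate, with a vector on the remaining sites. Its Schmidt coefficients across the $j$th translate of $A$ are therefore at most $2^{-k/2}\|\Pi\Omega_L\|$. By Lemma \ref{lem:PEPS}, the Schmidt coefficients of $\Pi\Phi$ sum to at most $D^{2\ell}\|\Pi\Phi\|$. Hence
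\[
|\langle\Pi\Phi,\Pi\Omega_L\rangle|\leq D^{2\ell}\,2^{-k/2}\,\|\Pi\Phi\|\,\|\Pi\Omega_L\|.
\]
Summing over these shapes and applying the Cauchy--Schwarz inequality gives \eqref{eq:overlap}.

For the last statement, take the largest $n$ with $t^{2(k+1)^2}\geq1/L$. Then $k$ is of order $(\log L)^{1/2}$. Also $J/L\to\infty$, so the second term of \eqref{eq:overlap} tends to $0$. The first term is at most $2^{-k/4}$ once $\log_2D\leq k/(8\ell)$. This inequality holds for large $L$, because $k/\ell$ is of order $(\log L)^{(\alpha-1)/(2\alpha)}$ and $(\alpha-1)/(2\alpha)>1/4-\varepsilon$.
\end{proof}

\subsection{The phase of the model and open boundaries}

The projection $h_p$ depends smoothly on $t\in[0,1/(200\sqrt q)]$, because $Q_p-tT_p$ has constant rank. Theorems \ref{thm:torus} and \ref{thm:gap} remain valid at $t=0$. There the Hamiltonian is classical, and its ground state is the vacant product state. So a uniformly gapped path of frustration-free Hamiltonians with unique ground states joins $\Omega_L$ to a product state. The lower bounds on bond dimension hold at every point of this path other than $t=0$.

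Periodic boundary conditions are not essential. The projection $h_p$ commutes with the projection onto the event that any given site other than $p$ is vacant. Hence, for a square $X\subset\Z^2$, the operator $H_X$ preserves the subspace on which all sites outside $X$ are vacant. Its restriction is a finite-range frustration-free Hamiltonian on $X$ with gap at least $1/2$. The unique ground state is given by \eqref{eq:Omega}, summed over the legal configurations supported in $X$. The proofs of Theorem \ref{thm:rank}(a) and Proposition \ref{prop:approx} apply to it without change.

\subsection{Ground states that are not translation invariant}

Theorem \ref{thm:infinite} concerns invariant states only. It does not exclude non-invariant ground states that contain an infinite snake of density zero. In particular, we do not claim that the model has local topological order in the sense of Michalakis and Zwolak \cite{MZ}. We leave open whether Question \ref{q:main} has a positive answer when that condition is added to its hypotheses.

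\end{document}
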